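\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\UG}{\mathsf{UG}}
\newcommand{\Lin}{\mathsf{Max}\textrm{-}\mathsf{2Lin}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Pp}{\mathbb P}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ctr}{ctr}

\title{An Approximation Scheme for Unique Games\\ on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

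\begin{document}
\maketitle

\begin{abstract}
We study the problem of minimizing the cost of the violated constraints in Unique Games with alphabet size $k$, when the constraint graph has $n$ vertices and no $K_r$ minor. We give a $(1+\delta)$-approximation algorithm that runs in time $k^{\mathrm{poly}(r)\log n/\delta}$. For fixed $r$ and $k$ this is a polynomial time approximation scheme, and it covers {\sf Min-UnCut} on every proper minor-closed class. When $r$ and $k$ are part of the input, we obtain the ratio $O(\min\{\log r,\sqrt{\log r\log k}\})$ in polynomial time. The best previous guarantees, for instances in which an $\ee$ fraction of the constraints must be violated, were $O(\ee\log r)$ for linear constraints and $O(\sqrt{r\ee})$ in general.

The scheme reroutes constraints through a few portal variables until the treewidth is logarithmic. The other two algorithms apply low diameter decomposition to the constraint graph and round inside the label extended graph.
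\end{abstract}

\section{Introduction}

An instance of Unique Games with alphabet size $k\ge2$, written $\UG_k$, consists of a graph $G=(V,E)$ on $n$ vertices, costs $c_e>0$, and permutations $\pi_{uv}=\pi_{vu}^{-1}$ of $[k]$ for $uv\in E$. An assignment $f:V\to[k]$ violates $uv$ if $f(v)\ne\pi_{uv}(f(u))$. We let
\[ \cost(f)=\sum_{e\text{ violated by }f}c_e,\qquad \OPT=\min_f\cost(f). \]
An $\alpha$-approximation is an assignment of cost at most $\alpha\cdot\OPT$. Thus, if the best assignment violates an $\ee$ fraction of the constraints, an $\alpha$-approximation violates at most an $\alpha\ee$ fraction. In $\Lin_k$ every permutation is a cyclic shift. In {\sf Min-UnCut} we have $k=2$ and every permutation swaps the two labels.

Khot~\cite{Khot} conjectured that nearly satisfiable instances are $\mathbf{NP}$-hard to tell from nearly unsatisfiable ones. Recent preprints prove this conjecture~\cite{UGT} and rule out every constant ratio for {\sf Min-UnCut} unless $\mathbf P=\mathbf{NP}$~\cite{UncutHard}. The best ratios known for general graphs are $O(\log n)$, by Gupta and Talwar~\cite{GT}, and $O(\sqrt{\log n\log k})$, by Chlamtac, Makarychev and Makarychev~\cite{CMM}. The latter extends the $O(\sqrt{\log n})$ ratio for {\sf Min-UnCut}~\cite{ACMM}.

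Alev and Lau~\cite{AL} showed that the dependence on $n$ disappears when $G$ is $K_r$-minor free. Their algorithms violate an $O(r\ee)$ fraction of the constraints for $\Lin_k$ and an $O(r\sqrt\ee)$ fraction for $\UG_k$. Better graph decompositions have since improved both bounds. Filtser~\cite{Filtser} obtained $O(\sqrt{r\ee})$ for $\UG_k$, and the decomposition of Conroy and Filtser~\cite{CF}, used in the algorithm of~\cite{AL}, gives $O(\ee\log r)$ for $\Lin_k$. That decomposition is optimal, so further progress needs different algorithms. We ask how close to $\OPT$ one can get for a fixed $r$, and whether general permutations are any harder than shifts.

\subsection{Our Results}

All our algorithms are randomized, and running times are in expectation. The main theorem replaces the ratio $O(\log r)$ by $1+\delta$, for arbitrary permutations.

\begin{theorem}\label{thm:scheme}
Given a $\UG_k$ instance on a $K_r$-minor free graph and $\delta\in(0,1]$, one can find an assignment of cost at most $(1+\delta)\OPT$ in time $k^{O(r^7\delta^{-1}\log n)}$ times a polynomial in the input size.
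\end{theorem}

The running time is polynomial for fixed $r$, $k$ and $\delta$. An exact algorithm cannot be expected, since {\sf Max-Cut} is $\mathbf{NP}$-hard on $K_6$-minor free graphs~\cite{Barahona}. When $k$ grows with $n$, the scheme is only quasi-polynomial. The next two theorems run in polynomial time for all $r$ and $k$.

\begin{theorem}\label{thm:lp}
There is an LP-based polynomial time algorithm for $\UG_k$ on $K_r$-minor free graphs whose output has expected cost $O(\log r)\cdot\OPT$, for every alphabet size.
\end{theorem}

\begin{theorem}\label{thm:sdp}
There is an SDP-based polynomial time $O(\sqrt{\log r\log k})$-approximation algorithm for $\UG_k$ on $K_r$-minor free graphs.
\end{theorem}

Theorem~\ref{thm:lp} improves $O(\sqrt{r\ee})$ to $O(\ee\log r)$ for general Unique Games. Taking $r=n+1$ in Theorems~\ref{thm:lp} and~\ref{thm:sdp} recovers the ratios of~\cite{GT} and~\cite{CMM}, so a better dependence on $r$ would give a better algorithm for all graphs. A graph of genus $g\ge2$ excludes $K_r$ for some $r=O(\sqrt g)$, so both theorems also hold with $\log g$ in place of $\log r$.

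\begin{corollary}
On $K_r$-minor free graphs, {\sf Min-UnCut} has a polynomial time approximation scheme for every fixed $r$, and a polynomial time $O(\sqrt{\log r})$-approximation algorithm when $r$ is part of the input.
\end{corollary}

\subsection{Related Work}

Baker's method~\cite{Baker,DHK} reaches bounded treewidth by deleting a fixed fraction of the total cost. This gives a scheme for maximizing the satisfied constraints, but no ratio for minimizing the violated ones. {\sf Min-UnCut} is solvable exactly on $K_5$-minor free graphs~\cite{Barahona}. We know of no earlier approximation scheme for it once $r\ge6$.

The work closest to Theorem~\ref{thm:scheme} is on metric embeddings. Improving on~\cite{CLPP}, Le~\cite{Le} recently embedded minor-free metrics into graphs of treewidth $O_r(\log n/\delta)$ with expected distortion $1+\delta$, and derived schemes for network design problems. So the logarithmic treewidth in Section~\ref{sec:scheme} is not new for fixed $r$. Le's proof also uses a minimax argument, balanced cuts with few centers, and the radius at which a ball reaches a prescribed volume. It handles minor-free graphs through the Robertson--Seymour structure theorem. What we add is the reduction from Unique Games, and a separator lemma that avoids the structure theorem and depends polynomially on $r$. That lemma adapts arguments of Englert et al.~\cite{EGKRTT} and of Alon, Seymour and Thomas~\cite{AST}. The passage from lengths to loads is due to R\"acke~\cite{Racke}.

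Theorem~\ref{thm:lp} uses a variant of the relaxation of~\cite{GT} and the repeated partial labeling of Kleinberg and Tardos~\cite{KT}. Theorem~\ref{thm:sdp} uses the orthogonal separators of~\cite{CMM} and the chaining argument of Arora, Rao and Vazirani~\cite{ARV}, phrased through expected maxima as in~\cite{Rothvoss}. Chang, Naor and Ren~\cite{CNR} localized that argument by moving points to nearby representatives, and we do the same. For uniform sparsest cut on graphs of genus $g$, the ratio $O(\sqrt{\log g})$ is due to Lee and Sidiropoulos~\cite{LS}.

\subsection{Organization}

Section~\ref{sec:decomp} states the decomposition results we use. Sections~\ref{sec:scheme}, \ref{sec:lp} and~\ref{sec:sdp} prove Theorems~\ref{thm:scheme}, \ref{thm:lp} and~\ref{thm:sdp}, respectively. Each gives an overview once its notation is in place.

\section{Low Diameter Graph Decompositions}\label{sec:decomp}

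Given edge lengths $\ell_e\ge0$, let $d$ be the shortest path distance in $G$ and $B(v,t)$ the closed ball of radius $t$ around $v$. The diameter of a set is always measured by $d$. We use two results of Conroy and Filtser.

\begin{theorem}[\cite{CF}]\label{thm:pad}
There is $\beta=O(\log r)$, $\beta\ge1$, with the following property. For every $K_r$-minor free graph with edge lengths and every $\Delta>0$, one can sample in polynomial time a partition of $V$ into clusters of diameter at most $\Delta$ such that, for all $v$ and $t$,
\[ \Pp[B(v,t)\text{ is not contained in one cluster}]\le\beta t/\Delta. \]
\end{theorem}

The bound is stated in~\cite{CF} for $t/\Delta$ below an absolute constant, and it extends to all $t$ by enlarging $\beta$. In particular, an edge $e$ is separated with probability at most $\beta\ell_e/\Delta$.

\begin{theorem}[\cite{CF}]\label{thm:cover}
For every $K_r$-minor free graph with edge lengths and every $\Delta>0$, one can find in polynomial time a family of clusters of diameter at most $\Delta$ such that every ball of radius $\Delta/9$ lies in some cluster and every vertex lies in at most $s=O(r^4)$ clusters.
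\end{theorem}

Fix one vertex in each cluster, and let $\ctr(u)$ be the fixed vertex of a cluster containing $B(u,\Delta/9)$. Then $d(u,\ctr(u))\le\Delta$. Also, $\ctr$ takes at most $s$ values on any ball $B(u,\Delta/9)$, since all the clusters involved contain $u$.

\section{The Approximation Scheme}\label{sec:scheme}

In this section $G$ is connected and has at least one edge, and all lengths are positive.

\subsection{Rerouted Instances}

A \emph{host} is a Unique Games instance $H$ obtained from the input by the operation below. Its variables include $V$. Each variable $y$ has a location $\loc(y)\in V$, with $\loc(v)=v$ for $v\in V$. Each edge $h$ of $H$ has a cost $c_h$ and a walk $W_h$ in $G$ between the locations of its ends. The constraint on $h$ is the composition of the permutations along $W_h$. The input itself is a host, with walks of one edge.

To \emph{split} an edge $h=y_1y_2$, write $W_h=W_1W_2$, choose an old or new variable $y$, and choose a path $Q$ from the last vertex of $W_1$ to $\loc(y)$. Replace $h$ by edges $y_1y$ and $yy_2$, both of cost $c_h$, with walks $W_1Q$ and $Q^{-1}W_2$. For $e\in E$, let $\load_H(e)$ be the sum over $h$ of $c_h$ times the number of times that $W_h$ traverses $e$.

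\begin{lemma}\label{lem:host}
Let $H$ be a host.
\begin{enumerate}
\item Every assignment $f$ of $H$ satisfies $\cost(f|_V)\le\cost_H(f)$.
\item Every assignment $f$ of $G$ satisfies $\cost_H(f\circ\loc)\le\sum_{e\text{ violated by }f}\load_H(e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The permutations along $Q$ and $Q^{-1}$ cancel. Hence an assignment that satisfies both new edges of a split satisfies the old edge, which gives the first claim. If $f$ satisfies every edge of $W_h$, then $f\circ\loc$ satisfies $h$, which gives the second.
\end{proof}

\subsection{Proof Overview}

A host of treewidth $O(\log n)$ can be solved exactly in time $k^{O(\log n)}$. By Lemma~\ref{lem:host}, it suffices to list a few such hosts so that the average load of each edge $e$ is close to $c_e$. Multiplicative weights reduce this to a problem about one length function $\ell$: find a host in which $\sum_e\ell_e\load_H(e)$ is close to the \emph{volume} $\sum_e c_e\ell_e$.

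We build the host recursively. At each step we take a balanced separator with about $m$ \emph{portals}, and split every separated edge through a portal. Lemma~\ref{lem:main} shows that the detours add only about a $1/m$ fraction to the volume. There are about $\log n$ levels, so $m\approx\log n/\delta$ is enough.

In a grid, one would form $m^2$ cells of equal volume and cut along $m$ of them. In general there may be far more than $m^2$ cells, as in a star. We therefore organize the cells into about $m^2$ \emph{hubs} and any number of light \emph{satellites}. Each satellite is adjacent to a hub and shares its portal.

\subsection{Algorithm}

The lengths $\ell$ and the integer $m$ are fixed throughout the recursion. The first call is made on the input instance, with $I=V$, $Y=\emptyset$ and $\mathcal E=E$.

\begin{algo}[Decompose]\label{alg:dec}\hfill\\
\textbf{Input:} a nonempty set $I\subseteq V$ and a set $Y$ of other variables, all with distinct locations, and a set $\mathcal E$ of host edges with one end in $I$ and the other in $I\cup Y$.\\
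\textbf{Output:} a sequence of splits and a tree of bags.
\begin{enumerate}
\item Give each $e\in E$ a capacity equal to its load from $\mathcal E$. Apply Lemma~\ref{lem:main} with $w$ uniform on $I$, and again with $w$ uniform on $\loc(Y)$ if $Y\neq\emptyset$. Let $P$ and $F$ be the unions of the outputs. Call the components of $G-P-F$ \emph{parts}.
\item For $p\in P$, let $y_p$ be the variable of $I\cup Y$ located at $p$, or a new variable located at $p$ if there is none. Create the bag $Y\cup\{y_p:p\in P\}$.
\item For each $h\in\mathcal E$ whose ends are located in different parts, take a vertex of $W_h$ closest to $P$. Split $h$ there through $y_p$, along a shortest path to the nearest $p\in P$.
\item For each part $X$ that meets $I$, recurse on $I\cap X$, on $\{y\in Y:\loc(y)\in X\}\cup\{y_p:p\in P\}$, and on the edges with an end in $I\cap X$. Attach the resulting trees to the bag.
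\end{enumerate}
\end{algo}

\subsection{Main Lemma}

For an edge $e$ and a vertex set $P$, let $d(e,P)$ be the distance to $P$ from the nearer end of $e$.

\begin{lemma}\label{lem:main}
There is $\Lambda=O(r^3\beta^{3/2})$ with the following property. Given capacities $c_e\ge0$, a probability measure $w$ on $V$, and an integer $m\ge\Lambda$, one can find in polynomial time a nonempty set $P\subseteq V$ and a set $F\subseteq E$ such that every component of $G-P-F$ has $w$-measure at most $1/2$, and
\[ |P|\le\Lambda m,\qquad \sum_{e\in F}c_e\,d(e,P)\le\frac{\Lambda}{m}\sum_{e\in E}c_e\ell_e. \]
\end{lemma}

We need two tools. The first is the connected zero-extension procedure of~\cite{EGKRTT}. We include a proof because we need a slightly different guarantee.

\begin{lemma}\label{lem:root}
For every nonempty $N\subseteq V$, one can sample a map $\varphi:V\to N$ such that each $\varphi^{-1}(p)$ is connected and contains $p$. Moreover, $R(u)=d(u,\varphi(u))$ satisfies, for every edge $uv$,
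\[ \E R(u)=O(\beta^2)\,d(u,N),\qquad \E\big[R(u)\,\mathbf 1[\varphi(u)\ne\varphi(v)]\big]=O(\beta^3)\,\ell_{uv}. \]
\end{lemma}
\begin{proof}
Assign each $p\in N$ to itself. Run rounds indexed by consecutive integers $i$, starting with $2^i\le\min_e\ell_e/4$. In round $i$, sample an independent partition from Theorem~\ref{thm:pad} with $\Delta=2^i$, using the trivial partition once $2^i$ exceeds the diameter. In each cluster, consider the connected components of the unassigned vertices. If a component has a neighbor in the same cluster that was assigned before this round, give the whole component the image of one such neighbor. The preimages stay connected, and a vertex assigned in round $i$ has $R\le2^{i+1}$.

Let $h=d(u,N)$, which we may assume is positive. Let $i_1$ be the least integer with $2^{i_1}\ge h/4$. Say that a round $i\ge i_1$ \emph{fails} if $B(u,h)$ is not inside one cluster. This has probability at most $q_i=\min\{1,\beta h/2^i\}$. Let $j\ge i_1$ be the first round that does not fail. In round $j$, a shortest path from $u$ to $N$ lies in one cluster, so $u$ is assigned by then and $R(u)\le2^{j+1}$. Since $q_i\le1/4$ for $i\ge i_1+\log_2(16\beta)$,
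\begin{equation}\label{eq:sum}
\sum_{j\ge i_1}2^{j+1}(1+j-i_1)\prod_{i_1\le i<j}q_i=O(\beta^2h).
\end{equation}
This proves the first bound, and also the second when $\ell_{uv}\ge h/2$.

Suppose $\ell_{uv}<h/2$. Then neither $u$ nor $v$ is assigned before round $i_1$. If $\varphi(u)\ne\varphi(v)$, then the first round $i$ that assigns one of them puts them in different clusters. That round fails, so $i_1\le i<j$. Round $i$ separates $u$ from $v$ with probability at most $\beta\ell_{uv}/2^i\le(4\beta\ell_{uv}/h)q_i$. By independence and a union bound over $i$, the second expectation is at most $4\be�ta\ell_{uv}/h$ times the sum in \eqref{eq:sum}.
\end{proof}

The second tool is a version of the separator theorem of~\cite{AST} in which every chosen node must also pay for its hub.

\begin{lemma}\label{lem:ast}
Let $K$ be a connected $K_r$-minor free graph whose nodes have sizes $b(s)\in[0,1]$ and nonnegative weights of total $1$. Let $Z$ be a set of nodes, and let $z:V(K)\to Z$ fix $Z$ and send every other node to a neighbor. If $|Z|+b(K)\le M$, then one can find in polynomial time a set $S$ such that every component of $K-S$ has weight at most $1/2$ and $b(S)+|z(S)|=O(r^3\sqrt M)$.
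\end{lemma}
\begin{proof}
Put $L=\lceil\sqrt M\rceil$ and $q=3rL$. Call a set $\Gamma$ \emph{small} if $b(\Gamma)\le q$, $|\Gamma\cap Z|\le q$ and $|z(\Gamma)|\le rq$. Let $\partial U$ denote the nodes outside $U$ that have a neighbor in $U$.

We maintain disjoint, connected, pairwise adjacent sets $Q_1,\dots,Q_t$, and a component $U$ of $K-\bigcup Q_i$ of weight more than $1/2$, such that each $Q_i\cap\partial U$ is small. Initially $t=0$. We discard any $Q_i$ that is not adjacent to $U$. Then $U,Q_1,\dots,Q_t$ form a clique minor, so $t\le r-2$. Let $A_i$ be the set of neighbors of $Q_i$ in $U$, and let $g_i$ be the hop distance to $A_i$ in $K[U]$. We choose a small set $\Gamma\subseteq U$ as follows.

\emph{Case 1: some node of $U$ has $g_i\le L$ for all $i$.} Let $\Gamma$ consist of this node and shortest paths from it to $A_1,\dots,A_t$. It has at most $q$ nodes, so it is small.

\emph{Case 2: there is no such node.} By averaging, for each $i$ there is $\tau_i\in\{0,\dots,L-1\}$ with
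\[ b(\{g_i=\tau_i\})+|Z\cap\{|g_i-\tau_i|\le1\}|\le3M/L\le3L. \]
Let $\Gamma=\bigcup_i\{g_i=\tau_i\}$. A node of $z(\Gamma)$ is either counted above or is one of the at most $tq$ nodes of $Z\cap\partial U$. So $\Gamma$ is small. A component of $K[U]-\Gamma$ that meets $A_i$ has $g_i<\tau_i$ throughout. Hence no component meets every $A_i$.

If all components of $K[U]-\Gamma$ have weight at most $1/2$, return $S=\Gamma\cup\partial U$, a union of fewer than $r$ small sets. Otherwise let $U'$ be the component of weight more than $1/2$. In Case 1, add $\Gamma$ as $Q_{t+1}$ and replace $U$ by $U'$.

In Case 2, choose $j$ with $A_j\cap U'=\emptyset$. Enlarge $Q_j$ to the component of $K[Q_j\cup(U\setminus U')]$ that contains it. Replace $U$ by the component of $K-\bigcup Q_i$ that contains $U'$. By maximality, every neighbor of the new $Q_j$ in the new $U$ lies in $U'$. The old $Q_j$ has no neighbor in $U'$, so the new $Q_j\cap\partial U$ is contained in $\Gamma$.

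The other sets $Q_i\cap\partial U$ can only shrink, so the invariant holds. In both cases $U$ gets strictly smaller, so the process ends.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
If $\sum_ec_e\ell_e=0$, take $F=E$ and let $P$ consist of a vertex of largest $w$-measure. Otherwise scale the capacities so that $\sum_ec_e\ell_e=1$.

\emph{Radii.} Let $\mu(v)=w(v)+\sum_{e\ni v}c_e\ell_e$, so that $\mu(V)=3$. Let $\rho(v)$ be the least $t\ge0$ with $\mu(B(v,t))\ge m^{-2}$. The function $\rho$ is $1$-Lipschitz. Scan the vertices by increasing $\rho$, and put $v$ in $N$ if $B(v,\rho(v))$ is disjoint from the balls chosen earlier. Then $|N|\le3m^2$, and $d(v,N)\le2\rho(v)$ for all $v$. Sample $\varphi$ from Lemma~\ref{lem:root}.

\emph{Cells.} For $e=uv$, put $\ell'_e=\ell_e/\max\{\rho(u),\rho(v),\ell_e\}$. Independently of $\varphi$, sample a partition from Theorem~\ref{thm:pad} for the lengths $\ell'$ and $\Delta=1/4$. Delete the edges separated by this partition or by $\varphi$, and call the remaining components \emph{cells}. Then
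\begin{equation}\label{eq:cell}
C\subseteq B(v,\rho(v)/3)\quad\text{for every cell $C$ and every $v\in C$.}
\end{equation}
Indeed, take a path from $v$ of $\ell'$-length at most $1/4$ and $\ell$-length $t$. Each of its edges has $\ell'_e<1$, and hence $\ell'_e\ge\ell_e/(\rho(v)+t)$. So $t\le(\rho(v)+t)/4$.

Define
\[ a(C)=\mu(C)+\sum_{uv\in E:\ u\in C,\ v\notin C}c_{uv}R(u). \]
The partition separates $uv$ with probability at most $4\beta\ell'_{uv}$, independently of $R(u)$, and $\E R(u)=O(\beta^2)\rho(u)$. Together with Lemma~\ref{lem:root}, this gives $\E\sum_Ca(C)=O(\beta^3)$. Resample until $\sum_Ca(C)=O(\beta^3)$. Call a cell \emph{heavy} if $a(C)>m^{-2}$.

\emph{Hubs and satellites.} For each $p\in N$, take a spanning tree of the adjacency graph of the cells in $\varphi^{-1}(p)$, and root it anywhere. Process the cells from the leaves up. Make a cell a \emph{hub} if the total $a$-value of this cell and of the descendants joined to it through non-hubs exceeds $m^{-2}$. Make the roots hubs as well. The totals that create hubs come from disjoint sets, so there are $O(\beta^3m^2)$ hubs. Every heavy cell is a hub. The components of the trees after removing the hubs are the \emph{satellites}. Each satellite $s$ has $a(s)\le m^{-2}$ and is adjacent to a hub $z(s)$ in the same tree.

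Contract every hub and every satellite to obtain a $K_r$-minor free graph $K$. Give node $s$ weight $w(s)$ and size $b(s)=\min\{1,m^2a(s)\}$. Apply Lemma~\ref{lem:ast}, with $Z$ the set of hubs and $M=O(\beta^3m^2)$. For a suitable $\Lambda$, it returns a nonempty set $S$ with $b(S)+|z(S)|\le\Lambda m/2$.

\emph{The separator.} For each $s\in S$ we add a portal to $P$ and choose a vertex set $D_s\supseteq s$ such that
\begin{equation}\label{eq:wrap}
\sum_{e\text{ leaving }D_s}c_e\,d(e,P)\le\frac{2b(s)}{m^2},\qquad w(D_s\setminus P)\le\frac{b(s)}{m^2}.
\end{equation}
If $s$ is not a heavy cell, let $D_s=s$. Its portal is the value of $\varphi$ on $z(s)$, which is also the value of $\varphi$ on $s$. Then \eqref{eq:wrap} follows from the definition of $a$.

If $s$ is a heavy cell, then $b(s)=1$, and its portal is any $v\in s$. When $\rho(v)=0$, we have $s=\{v\}$ by \eqref{eq:cell} and take $D_s=s$. When $\rho(v)>0$, we have $\mu(B(v,2\rho(v)/3))<m^{-2}$. For $t$ uniform in $[\rho(v)/3,2\rho(v)/3]$, the edges leaving $B(v,t)$ therefore have expected capacity at most $3m^{-2}/\rho(v)$. Let $D_s=B(v,t)$ for the best such $t$. It contains $s$ by \eqref{eq:cell}, and it satisfies \eqref{eq:wrap}.

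Let $D=\bigcup_{s\in S}D_s$, and let $F$ be the set of edges leaving $D$. Each hub in $z(S)$ accounts for at most two portals, so $|P|\le\Lambda m$. Summing \eqref{eq:wrap} gives $\sum_{e\in F}c_ed(e,P)\le\Lambda/m$ and $w(D\setminus P)\le1/2$. Every component of $G-P-F$ lies either in $D\setminus P$ or in a component of $K-S$, so it has measure at most $1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scheme}}

We first analyze Algorithm~\ref{alg:dec} with $m=\lceil8\Lambda(1+\log_2n)/\delta\rceil$.

\begin{lemma}\label{lem:dec}
Algorithm~\ref{alg:dec} runs in time polynomial in the input size and $1/\delta$. It produces a host $H$ and a tree decomposition of $H$ with bags of size at most $6\Lambda m$, such that
\[ \sum_e\ell_e\load_H(e)\le(1+\delta)\sum_e\ell_ec_e. \]
\end{lemma}
\begin{proof}
After Step 3, an edge with an end in $I\cap X$ has its other end located in $X$ or in $P$. So the recursive calls are valid, and they receive disjoint sets of edges. Every other edge has both ends in the bag.

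Each call halves $|I|$, so there are at most $1+\log_2n$ levels. The next set $Y$ has size at most $|Y|/2+2\Lambda m$. Hence $|Y|\le4\Lambda m$ always, and the bound on the bags follows. Each variable is introduced by exactly one call, as some $y_p\notin Y$. Any other bag containing it does so through $Y$, and then the parent bag contains it too. So the bags form a tree decomposition.

If $h$ is split, then $W_h$ meets $P$ or traverses some $e\in F$. The split adds no length in the first case, and at most $2d(e,P)$ in the second. By Lemma~\ref{lem:main}, a call increases the total of $c_h\ell(W_h)$ over its edges by a factor of at most $1+4\Lambda/m$. Over all levels, this factor is at most $e^{\delta/2}\le1+\delta$.

Finally, each original edge is replaced by a path of host edges, of which only the first and last can be passed to a recursive call. So it undergoes at most two splits per level, and each split lengthens a walk by at most $n$ edges. The host therefore has polynomial size.
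\end{proof}

We now run multiplicative weights. Put $\Omega=4|E|/\delta$, and start with weight $1$ on every edge. In each round, let $q$ be the weights normalized to have sum $1$. Apply Lemma~\ref{lem:dec} with $\ell_e=(q_e+\delta/|E|)/c_e$. The ratios $\gamma_e=\load_H(e)/c_e$ satisfy
\[ \sum_e(q_e+\delta/|E|)\gamma_e\le(1+\delta)^2. \]
In particular, $\gamma_e\le\Omega$. Multiply the weight of $e$ by $1+\delta\gamma_e/\Omega$, which is at least $(1+\delta)^{\gamma_e/\Omega}$.

After $T$ rounds, the total weight is at most $|E|\exp(T\delta(1+\delta)^2/\Omega)$. Take $T=\lceil\Omega\delta^{-2}\ln(2|E|)\rceil$, and compare the weight of a single edge with the total. The average of $\gamma_e$ over the rounds is then at most
\[ \frac{\delta^2+\delta(1+\delta)^2}{\ln(1+\delta)}=1+O(\delta)\qquad\text{for every }e\in E. \]

Apply the second part of Lemma~\ref{lem:host} to an optimal assignment of $G$. It shows that one of the $T$ hosts has optimum at most $(1+O(\delta))\OPT$. Solve every host exactly by dynamic programming, with tables of size $k^{6\Lambda m}$, and return the best restriction to $V$. By the first part of Lemma~\ref{lem:host}, its cost is at most $(1+O(\delta))\OPT$. Since $\Lambda m=O(r^6\log^3r\cdot\delta^{-1}\log n)$, rescaling $\delta$ proves the theorem. \qed

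\section{Arbitrary Alphabets}\label{sec:lp}

\subsection{Linear Programming Relaxation}

The \emph{label extended graph} has node set $V\times[k]$. Each $uv\in E$ has $k$ \emph{lifts} in it, which join $(u,a)$ to $(v,\pi_{uv}(a))$. The relaxation has a variable $p(x)\ge0$ for each node and a length $\hat\ell_{xy}$ for each lift. Let $\hat d$ be the distance under $\hat\ell$, and let $\ell_e$ be the total length of the lifts of $e$.
\[
\boxed{\begin{aligned}
\min\ &\textstyle\sum_e c_e\ell_e\\
\text{subject to }\ &\textstyle\sum_a p(u,a)=1&&\text{for }u\in V,\\
&\hat\ell_{xy}\ge|p(x)-p(y)|&&\text{for every lift }xy,\\
&\hat d((u,a),(u,b))\ge p(u,a)&&\text{for }u\in V,\ a\ne b.
\end{aligned}}
\]
Given an assignment, let $p$ be its indicator and let $\hat\ell_{xy}=|p(x)-p(y)|$. This is feasible, so the optimum is at most $2\OPT$. The last constraints can be separated by computing shortest paths.

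\subsection{Proof Overview}

The algorithm of~\cite{AL} propagates labels along a tree in each cluster. An edge may then be violated with probability comparable to the cluster's diameter, and this causes the square root. We instead grow a ball in the label extended graph. The ball may miss some vertices of the cluster, but it cuts each edge with probability proportional to the edge's own length. We can therefore use clusters of constant diameter and repeat.

\subsection{Rounding Algorithm}

\begin{algo}[$\UG_k$]\label{alg:lp}\hfill\\
\textbf{Input:} an optimal solution $p,\hat\ell$ of the relaxation.\\
\textbf{Output:} an assignment, built by repeating the following independent rounds on all of $G$ until every vertex has a label.
\begin{enumerate}
\item Sample a partition from Theorem~\ref{thm:pad} with lengths $\ell$ and $\Delta=1/8$.
\item In each cluster $C$, fix $z\in C$. Choose $a$ with probability $p(z,a)$, and then $\tau$ uniformly in $[0,p(z,a)/4]$. Select all $(v,b)$ with $v\in C$ and $\hat d((z,a),(v,b))\le\tau$.
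\item If $(v,b)$ is selected and $v$ has no label yet, give it the label $b$.
\end{enumerate}
\end{algo}

\subsection{Proof of Theorem~\ref{thm:lp}}

Consider one round, and condition on the partition. Two selected nodes of the same vertex would be within distance $p(z,a)/2$ of each other. Both have $p$-value at least $3p(z,a)/4$, since $p$ is $1$-Lipschitz. This contradicts the last constraint, so at most one node of each vertex is selected.

For $v\in C$, lift a shortest path from $z$ to $v$ starting at $(z,a)$, and let $D_a$ be the length of the lift. Then $\sum_aD_a=d(z,v)\le1/8$. No node of $v$ is selected with probability at most $\sum_a4D_a\le1/2$. In particular, the expected number of rounds is $O(\log n)$.

Say that an edge $e$ is \emph{broken} if some lift of it has exactly one selected end. Suppose both ends of $e$ are in $C$, and let $xy$ be a lift. A fixed label $a$ is chosen and breaks this lift with probability at most $4\hat\ell_{xy}$. This probability is zero unless $x$ or $y$ is within distance $p(z,a)/4$ of $(z,a)$. By the last constraint, each of $x$ and $y$ has this property for at most one $a$ with $p(z,a)>0$. Summing over lifts, $e$ is broken with probability at most $8\ell_e$. The partition separates $e$ with probability at most $8\beta\ell_e$, so without conditioning the bound is $8(\beta+1)\ell_e$.

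Now consider the first round that selects a node of either end of $e$. If $e$ is not broken in that round, both ends receive their labels and $e$ is satisfied. Each round selects such a node with probability at least $1/2$. Hence $e$ is violated with probability at most $16(\beta+1)\ell_e$, and the expected cost is at most $32(\beta+1)\OPT$. \qed

\section{Small Alphabets}\label{sec:sdp}

\subsection{Semidefinite Programming Relaxation}

We use the standard relaxation with triangle inequalities~\cite{CMM}, and ignore numerical precision as usual. It has a vector $v_x$ for each node of the label extended graph. Put $p(x)=\|v_x\|^2$ and $\hat\ell_{xy}=\|v_x-v_y\|^2$, and define $\ell_e$ as before.
\[
\boxed{\begin{aligned}
\min\ &\Vol=\textstyle\sum_e c_e\ell_e\\
\text{subject to }\ &\textstyle\sum_a p(u,a)=1,\quad \ip{v_{(u,a)}}{v_{(u,b)}}=0\quad\text{for }u\in V,\ a\ne b,\\
&\|\cdot\|^2\text{ satisfies the triangle inequality on }\{0\}\cup\{v_x\}.
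\end{aligned}}
\]
The optimum is at most $2\OPT$, and $p,\hat\ell$ is feasible for the linear program of Section~\ref{sec:lp}. If $\Vol=0$, Algorithm~\ref{alg:lp} satisfies every constraint, so assume $\Vol>0$.

Let $X$ be the set of nodes with $p(x)>0$, and put $\bar v_x=v_x/\|v_x\|$. Let $\vol(u)=\sum_{e\ni u}c_e\ell_e$. Then $\mu(u,a)=p(u,a)\vol(u)/(2\Vol)$ is a probability measure on $X$. Give each lift $xy$ of $e$ with $x,y\in X$ the length
\[ \ell_e+\hat\ell_{xy}/\max\{p(x),p(y)\}, \]
and let $\lambda$ be the resulting distance on $X$. We claim that
\begin{equation}\label{eq:holder}
\|\bar v_x-\bar v_y\|^2\le2\lambda(x,y)\qquad\text{whenever }\lambda(x,y)\le1/2.
\end{equation}
Let $p^*$ be the largest value of $p$ on a $\lambda$-shortest path from $x$ to $y$. The $\hat\ell$-length of this path is at most $\lambda(x,y)p^*$. So $p\ge p^*/2$ along it, and $\|v_x-v_y\|^2\le\lambda(x,y)p^*$. Now use $\|\bar v_x-\bar v_y\|^2\le\|v_x-v_y\|^2/(\|v_x\|\|v_y\|)$.

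\subsection{Proof Overview}

The main step is to approximate the unit vectors $\bar v_x$ by a Lipschitz map. In~\cite{ARV,CMM}, the Lipschitz constant is $O(\sqrt{\log n})$ because the analysis takes a maximum of about $n$ Gaussians. We first move each vector to a center from Theorem~\ref{thm:cover}. Only $O(r^4k)$ different vectors then occur in any small ball, and the analysis never leaves such a ball. Gaussian threshold rounding loses a further factor $O(\sqrt{\log k})$.

\subsection{Main Lemma}

\begin{lemma}\label{lem:lip}
One can find in polynomial time a set $Y\subseteq X$ with $\mu(Y)\ge1/2$ and a map $\psi$ from $X$ to Euclidean space that is $L$-Lipschitz for $\lambda$, where $1\le L=O(\sqrt{\log(rk)})$, such that
\[ |\ip{\psi(x)}{\psi(y)}-\ip{\bar v_x}{\bar v_y}|\le1/100\qquad\text{for all }x,y\in Y. \]
\end{lemma}
\begin{proof}
The proof uses absolute constants $T\ge1$, $\sigma>0$ and $\kappa\in(0,1/2]$, chosen later.

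\emph{Centers.} Apply Theorem~\ref{thm:cover} with lengths $\ell$ and $\Delta=\kappa^2$. For $x=(u,a)$, lift a fixed shortest path from $u$ to $\ctr(u)$ starting at $x$. Let $x'$ be the end of the lift and $D(x)$ its $\hat\ell$-length, so that $\sum_aD(u,a)\le\kappa^2$. Call $x\in X$ \emph{regular} if $D(x)\le\kappa p(x)$. The other nodes have $\mu$-measure at most $\kappa$. For regular $x$, we have $p(x')\ge(1-\kappa)p(x)$, and $w_x=\bar v_{x'}$ satisfies $\|w_x-\bar v_x\|^2\le2\kappa$.

Fix a regular $x$, and consider the regular $y$ with $\lambda(x,y)\le\kappa^2/9$. By \eqref{eq:holder}, they satisfy $\|w_y-w_x\|\le4\sqrt\kappa$. Since $\lambda$ dominates the distance in $G$, they have at most $sk$ different vectors $w_y$. Put $J=\lceil\sqrt{2\ln(sk)}\rceil$ and $h=\kappa^2/(9J)$.

\emph{Conflicts.} Let $g$ be a standard Gaussian vector. A \emph{conflict} is a pair $(x,y)$ of regular nodes with $\lambda(x,y)\le h$ and $\ip g{w_y-w_x}>\sigma$. Greedily find a maximal fractional matching $m_g$ of conflicts, in which each node $x$ carries total weight at most $\mu(x)$. Let $|m_g|$ be its total weight. We show that
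\begin{equation}\label{eq:match}
\E|m_g|\le12\sqrt\kappa/\sigma.
\end{equation}
For regular $x$ and $0\le j\le J$, define
\[ M_j(x)=\max\{\ip g{w_y-w_x}:y\text{ regular},\ \lambda(x,y)\le jh\},\qquad H_j(x)=\E M_j(x). \]
The usual bound on Gaussian maxima gives $0\le H_0(x)\le\dots\le H_J(x)\le4\sqrt\kappa J$. As a function of $g$, $M_j(x)$ is $4\sqrt\kappa$-Lipschitz. By the Gaussian Poincar\'e inequality, $\zeta_j(x)=|M_j(x)-H_j(x)|$ has expectation at most $4\sqrt\kappa$.

Let $(x,y)$ be a conflict and $j<J$. The ball of radius $jh$ around either node lies in the ball of radius $(j+1)h$ around the other. Hence $M_{j+1}(x)\ge M_j(y)+\sigma$. Since $\ip g{w_x}$ and $\ip g{w_y}$ have mean zero, also $H_{j+1}(y)\ge H_j(x)$. Together these give
\[ \sigma\le\big(H_{j+1}(x)-H_j(x)\big)+\big(H_{j+1}(y)-H_j(y)\big)+\zeta_{j+1}(x)+\zeta_j(y). \]
All four terms are nonnegative. Summing with weights $m_g$ and taking expectations,
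\[ \sigma\E|m_g|\le\sum_{x\text{ regular}}\mu(x)\big(H_{j+1}(x)-H_j(x)\big)+8\sqrt\kappa. \]
Averaging over $j=0,\dots,J-1$ proves \eqref{eq:match}.

\emph{One coordinate.} Let $X_g$ be the set of regular nodes not saturated by $m_g$. By maximality it contains no conflict, and $\E\mu(X\setminus X_g)\le\kappa+24\sqrt\kappa/\sigma$. Write $[\cdot]_T$ for truncation to $[-T,T]$. Put $L=2T/h$ and
\[ \psi_g(x)=\min\Big\{T,\ \min_{y\in X_g}\big([\ip g{w_y}]_T+L\lambda(x,y)\big)\Big\}. \]
This function is $L$-Lipschitz and takes values in $[-T,T]$. For $x\in X_g$, it is within $\sigma$ of $[\ip g{w_x}]_T$. Indeed, a node $y\in X_g$ within distance $h$ of $x$ is not in conflict with $x$, and any other $y$ contributes at least $T$. Writing $\chi$ for a standard normal variable, we get
\[ \E\sum_x\mu(x)\big(\psi_g(x)-\ip g{\bar v_x}\big)^2\le2\Big(\E(\chi-[\chi]_T)^2+2\sigma^2+4\kappa+4T^2\big(\kappa+24\sqrt\kappa/\sigma\big)\Big). \]
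Choose $T$, then $\sigma$, and then $\kappa$, so that this is at most $\eta=10^{-6}$.

\emph{The map.} Take $N=O(\log(nk))$ independent vectors $g_i$. Let $\psi=N^{-1/2}(\psi_{g_i})_i$, which is $L$-Lipschitz, and let $\tilde v_x=N^{-1/2}(\ip{g_i}{\bar v_x})_i$. By the Johnson--Lindenstrauss lemma and Markov's inequality, the following hold together with probability at least $1/2$: the $\tilde v_x$ have the inner products of the $\bar v_x$ up to an error of $10^{-3}$, and $\sum_x\mu(x)\|\psi(x)-\tilde v_x\|^2\le4\eta$. Resample until they hold, and take $Y=\{x:\|\psi(x)-\tilde v_x\|^2\le8\eta\}$.
\end{proof}

\subsection{Rounding Algorithm}

Put $t=\sqrt{6\ln(2k)}$ and $\xi_0=10^{-4}/L$. Call $x\in X$ \emph{near} if $\lambda(x,Y)\le\xi_0$. Compare each near node with its closest node of $Y$, using \eqref{eq:holder} and Lemma~\ref{lem:lip}. This shows that near nodes have $\|\psi(x)\|\ge0.99$. It also shows that the unit vectors $\bar\psi=\psi/\|\psi\|$ of two near nodes of the same vertex have inner product at most $1/2$.

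\begin{algo}[Partial assignment]\label{alg:sdp}\hfill\\
\textbf{Input:} a feasible solution of the relaxation, and $Y,\psi$ from Lemma~\ref{lem:lip}.\\
\textbf{Output:} labels for a set $A\subseteq V$.
\begin{enumerate}
\item Independently choose $\theta\in(0,1]$ and $\xi\in[0,\xi_0]$ uniformly, and a standard Gaussian vector $\gamma$.
\item Select each $x\in X$ with $p(x)\ge\theta$, $\lambda(x,Y)\le\xi$ and $\ip\gamma{\bar\psi(x)}\ge t$.
\item Let $A$ be the set of vertices with exactly one selected node, and label them accordingly.
\end{enumerate}
\end{algo}

\subsection{Proof of Theorem~\ref{thm:sdp}}

Let $\alpha=\Pp[\chi\ge t]$, so that $\alpha\ge k^{-O(1)}$. A node $x\in Y$ is selected with probability $\alpha p(x)$. If another node $y$ of the same vertex is selected too, then $\ip\gamma{\bar\psi(x)+\bar\psi(y)}\ge2t$, where the sum has norm at most $\sqrt3$. So both are selected with probability at most
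\[ p(x)\Pp[\chi\ge2t/\sqrt3]\le p(x)\,\alpha e^{-t^2/6}=\frac{\alpha p(x)}{2k}. \]
A union bound over $y$, together with $\mu(Y)\ge1/2$, gives $\E\vol(A)\ge\alpha\Vol/2$.

Let $\cost(A)$ be the total cost of the edges that leave $A$ or are violated inside $A$. Each such edge has a lift $xy$ with $x$ selected and $y$ not selected. We bound the probability of this event according to the first test in Step 2 that $y$ fails.
\begin{itemize}
\item The first test contributes at most $\alpha\hat\ell_{xy}$. This includes the case $y\notin X$.
\item The second test contributes at most $\alpha p(x)\lambda(x,y)/\xi_0$.
\item For the third test, let $\omega=O(L\lambda(x,y))$ be the angle between $\bar\psi(x)$ and $\bar\psi(y)$. The projection of $\gamma$ to a plane containing them has norm at least $t$ with probability $e^{-t^2/2}=O(t\alpha)$. Given this norm, the directions that pass the test for $x$ and for $y$ form two arcs that differ by a rotation of $\omega$. So the contribution is $O(t\alpha L)\,p(x)\lambda(x,y)$.
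\end{itemize}
For a lift $xy$ of $e$ inside $X$, we have $p(x)\lambda(x,y)\le p(x)\ell_e+\hat\ell_{xy}$. Summing over all lifts in both directions gives $\E\cost(A)\le\alpha D\Vol/4$ for some $D=O(tL)$.

Thus $\vol(A)-\cost(A)/D$ has expectation at least $\alpha\Vol/4$. It never exceeds $2\Vol$, so it is positive with probability at least $\alpha/8$. Repeat Algorithm~\ref{alg:sdp} until this happens. Then fix the labels of $A$, and continue on $G-A$ with the same vectors $v_x$, recomputing all quantities derived from them.

Each step removes at least one vertex, and the volumes of the remaining vertices can only decrease. So the total cost is at most $D\sum_u\vol(u)\le4D\cdot\OPT$. Here $D=O(\sqrt{\log k\log(rk)})$, which proves the theorem for $k\le r$. For $k>r$, it follows from Theorem~\ref{thm:lp}. \qed

\section{Discussions and Open Problems}

We have not obtained a polynomial time approximation scheme for fixed $r$ and unbounded $k$. In that range, our results give the ratio $O(\log r)$ in polynomial time and the ratio $1+\delta$ in time $n^{O_r(\delta^{-1}\log k)}$. Is there a scheme whose running time is polynomial in both $n$ and $k$? The only step of Theorem~\ref{thm:scheme} that depends superpolynomially on $k$ is the dynamic program. Hosts of smaller treewidth seem unlikely to help, as embeddings of planar metrics with constant distortion need treewidth $\Omega(\log n)$~\cite{CG}. A more promising route may be to show that some nearly optimal assignment uses only a few distinct labels in each bag.

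A second question is whether, for fixed $k$, the dependence on $r$ and $\delta$ can be taken out of the exponent of $n$.

\end{document}
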